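\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\DeclareMathOperator\Gal{Gal}
\DeclareMathOperator\Mon{Mon}
\DeclareMathOperator\IMG{IMG}
\DeclareMathOperator\Stab{Stab}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\ord{ord}
\DeclareMathOperator\supp{supp}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\mP}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\fP}{\mathfrak P}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Iterated monodromy groups of polarized endomorphisms]{Polarized endomorphisms with small iterated monodromy groups and Bowman's conjecture}
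\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a polarized endomorphism $f$ of a normal complex projective variety of any dimension, we determine when the Galois groups of the iterates $f^n$ are small. Either $f$ is a self-covering of an orbifold, its iterated monodromy group is virtually nilpotent, and these Galois groups grow exponentially in $n$; or the iterated monodromy group is not virtually solvable, and they grow doubly exponentially. We deduce a gap in the degrees of fields of iterated preimages over number fields. We also prove Bowman's conjectural characterization of Chebyshev-like maps for all polynomial maps with a polarized compactification, and observe that it fails for general polynomial maps.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $X$ be a normal complex projective variety of dimension $N\geq 1$, and let $f:X\to X$ be a \emph{polarized} endomorphism, that is, $f^*\cL\cong\cL^{\otimes q}$ for an ample line bundle $\cL$ and an integer $q\geq 2$. The basic examples are the endomorphisms of $\mP^N$ of degree greater than one. Let $\Mon(f^n)$ be the Galois group of the Galois closure of the $n$-th iterate of $f$. The inverse limit
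$$G(f):=\varprojlim_n\Mon(f^n)$$
is the (profinite) \emph{iterated monodromy group} of $f$. It describes the generic Galois action on backward orbits, and is therefore a basic invariant in arithmetic dynamics, cf.\ \cite{Jon} and \cite[\S5]{BIJMST}. For post-critically finite (PCF) maps it is the closure of the discrete group $\IMG(f)$ of Nekrashevych \cite{Nek}.

A first problem about these groups is to determine for which $f$ they are ``small''. For $N=1$, they are known to be large for generic polynomials \cite{Odo}, they were computed for quadratic polynomials in \cite{Pin}, and their fixed-point proportions were recently determined for all polynomials \cite{FR}. Much less is known for $N>1$. Besides the monodromy of general endomorphisms of $\mP^N$, studied in \cite{Zha}, only a few examples have been computed, see \cite{BK,Bow}. In particular, Bowman \cite{Bow} showed that the Chebyshev-like maps of $\C^N$ give the affine Weyl groups, and conjectured a converse. On the arithmetic side, Ji, Song and Xie \cite{JSX} recently classified the non-exceptional backward orbits of polarized endomorphisms whose Galois groups are virtually \emph{abelian}.

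In this paper, we solve the problem in all dimensions for the two natural meanings of smallness: virtual solvability, and slow growth of $\#\Mon(f^n)$. For a prime divisor $E$ of $X$, let $e(E)$ be the ramification index of $f$ along $E$. Say that $f$ is \emph{parabolic} if there is a function $\mu$ on the prime divisors of $X$, with values in $\{1,2,\ldots\}\cup\{\infty\}$ and equal to $1$ with finitely many exceptions, such that\footnote{For $\Delta:=\sum_E(1-1/\mu(E))E$, this is the ramification formula $K_X+\Delta=f^*(K_X+\Delta)$.}
$$\mu(f(E))=e(E)\mu(E)\quad\text{for all }E.$$
On $\mP^1$ these are the conjugates of $x^{\pm q}$, the conjugates of the Chebyshev polynomials $\pm T_q$, and the Latt\`es maps \cite{DH}. In higher dimensions, they are closely tied to finite quotients of torus bundles over abelian varieties, see \cite{DS,MYY,JSX}.

\begin{theorem}\label{thm:intro}
Let $f$ be a polarized endomorphism of a normal complex projective variety of positive dimension.\\
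(1) If $f$ is parabolic, then $G(f)$ is virtually nilpotent, and there is $C>1$ such that $\#\Mon(f^n)\leq C^n$ for all $n$.\\
(2) If $f$ is not parabolic, then $G(f)$ is not virtually solvable, and there is $\lambda>1$ such that $\#\Mon(f^n)\geq\exp(\lambda^n)$ for all large $n$.
\end{theorem}

Part (1) is to be expected from the structure theory in \cite{DS,MYY,JSX}, although our proof does not use that theory. The main content is Part (2), which assumes nothing on $\Mon(f)$, on the critical orbits, or on the singularities of $X$. If $f$ is not PCF, every $\lambda<q$ is admissible, and in general no $\lambda>q$ is, see Example \ref{exam:sharp}. We do not determine the best $\lambda$ for PCF maps.

Together with Hilbert's irreducibility theorem, the theorem gives a gap for fields of iterated preimages.

\begin{cor}\label{cor:spec}
Let $f$ be an endomorphism of $\mP^N$ of degree greater than one, defined over a number field $k\subset\C$.\\
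(1) If $f$ is parabolic, there is $C>1$ such that $[k(f^{-n}(a)):k]\leq C^n$ for all $n$ and all $a\in\mP^N(k)$.\\
(2) Otherwise there is $\lambda>1$ such that, for each large $n$, one has $[k(f^{-n}(a)):k]\geq \exp(\lambda^n)$ for all $a$ outside a thin subset of $\mP^N(k)$.
\end{cor}

The thin set depends on $n$, and we make no claim on the whole backward orbit of a fixed $a$ in case (2).

We next turn to Bowman's conjecture. Let $\Phi\subset\R^N$ be a root system with Weyl group $W$ and coroot lattice $Q^\vee$, and let $\widetilde W=Q^\vee\rtimes W$ be its affine Weyl group. The quotient $\C^N/\widetilde W$ is isomorphic to $\C^N$, and multiplication by an integer $m\geq2$ descends to the \emph{Chebyshev-like} polynomial map $T_{\Phi,m}$ of Veselov and Hoffman--Withers, see \cite[\S1]{Bow}. The conjecture asserts that a PCF map of $\C^N$ whose iterated monodromy group is an affine Weyl group has a Chebyshev-like iterate. Without some restriction this fails for a simple reason, see Remark \ref{rem:bowman}. It holds, however, in the polarized setting:

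\begin{theorem}\label{thm:bowman}
Let $f:\C^N\to\C^N$ be a PCF polynomial map which extends to a polarized endomorphism of a normal projective compactification of $\C^N$. If $\IMG(f)$ is isomorphic to the affine Weyl group of a root system $\Phi$, then some iterate of $f$ is conjugate to a map $T_{\Phi,m}$ by a polynomial automorphism.
\end{theorem}

The assumption holds for every polynomial map which extends to a noninvertible endomorphism of $\mP^N$. It also holds for every $T_{\Phi,m}$, by taking the quotient by $W$ of the toric variety of the fan of Weyl chambers.

\subsubsection*{The source of largeness}
Both assertions of Theorem \ref{thm:intro}(2) come from inertia elements which fix two vertices of the preimage tree, and act trivially below one of them but not below the other. Such nondiagonal inertia elements are used in \cite[\S6]{KNR} to obtain large kernels for compositions with almost simple monodromy groups. Here all the groups $\Mon(f^n)$ may be solvable. We compensate for this by requiring that the two vertices lie in one orbit of the normal subgroup generated by the inertia elements in question, see \S\ref{sec:criterion}.

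The main theorem, Theorem \ref{thm:main}, asserts that this requirement can be met unless $f$ is parabolic. If a critical divisor has an infinite orbit, a failure produces a differential form with infinitely many divisors of zeros or poles. If $f$ is PCF, we show in \S\ref{sec:pi1} that a certain orbifold fundamental group has polynomial growth, and rule out a failure by means of an Albanese map.

\section{Preliminaries}\label{sec:prelim}
Throughout, $X,f,\cL,q,N$ are as in \S\ref{sec:intro}, so that $f$ is finite of degree $d:=q^N$. We write $G:=G(f)$. Unless it is given as a sum or a pullback, a \emph{divisor} is a prime divisor.

\subsection{Ramification along backward orbits}
For a divisor $E$, let $e_n(E)$ be the ramification index of $f^n$ along $E$, let $r_n(E)$ be the degree of $E\to f^n(E)$, and put $\deg E:=\cL^{N-1}\cdot E$. For all divisors $E$ and $P$ one has
\begin{equation}\label{eq:degree}
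r_n(E)\deg f^n(E)=q^{n(N-1)}\deg E,\qquad \sum_{f^n(E)=P}e_n(E)r_n(E)=d^n.
\end{equation}
We call $E$ \emph{critical} if $e_1(E)>1$, and \emph{post-critical} if $E=f^n(C)$ for some critical $C$ and $n\geq 1$. The map $f$ is PCF if there are finitely many post-critical divisors. The \emph{backward orbit} of $P$ is the set of divisors $E$ with $f^n(E)=P$ for some $n\geq0$. We call $P$ \emph{cuspidal} if this set is finite.

\begin{lemma}\label{lem:cusp}
(1) A divisor $P$ is cuspidal if and only if $f(P)$ is, and if and only if $f^k(P)=P$ and $e_k(P)=q^k$ for some $k\geq1$. In this case $(f^k)^*P=q^kP$. In particular, the cuspidal divisors are post-critical and finite in number.\\
(2) The backward orbit of a noncuspidal divisor contains a divisor which is not post-critical.
\end{lemma}
\begin{proof}
(1) Suppose the backward orbit $S$ of $P$ is finite. The sets of preimages of the members of $S$ are disjoint nonempty subsets of $S$. Hence each is a singleton, and $f$ permutes $S$. Thus $f(P)$ is cuspidal, and $P$ is its own only preimage under some $f^k$. By \eqref{eq:degree}, a divisor fixed by $f^k$ is its own only preimage if and only if $e_k(P)=q^k$. The remaining assertions follow, since the cycle of such a $P$ contains a critical divisor.

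(2) An infinite backward orbit contains a nonperiodic divisor $E$. The sets of components of $f^{-n}(E)$, $n\geq0$, are pairwise disjoint, so only finitely many of them contain a critical divisor. For large $n$, no component of $f^{-n}(E)$ is therefore post-critical.
\end{proof}

For noncuspidal $P$ we may thus define the nonempty set
$$\Lambda(P):=\{e_n(E)\,:\, n\geq 0,\ f^n(E)=P,\ E\text{ is not post-critical}\},$$
and put $\nu(P):=\gcd\Lambda(P)$. For cuspidal $P$ put $\nu(P):=\infty$. Note that $\nu(P)=1$ unless $P$ is post-critical, and that for noncuspidal $E$,
\begin{equation}\label{eq:Lambda}
e_n(E)\Lambda(E)\subseteq\Lambda(f^n(E)),\qquad \nu(f^n(E))\mid e_n(E)\nu(E).
\end{equation}

\begin{lemma}\label{lem:parabolic}
The map $f$ is parabolic if and only if it is PCF and $\#\Lambda(P)=1$ for every noncuspidal $P$.
\end{lemma}
\begin{proof}
If the latter conditions hold, take $\mu=\nu$ and use \eqref{eq:Lambda}. Conversely, given $\mu$, every post-critical divisor has $\mu>1$, so $f$ is PCF. If $E$ is not post-critical, then $\mu$ is constant on its backward orbit, which is infinite. Hence $\mu(E)=1$, and $\Lambda(P)=\{\mu(P)\}$ for all noncuspidal $P$.
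\end{proof}

\subsection{The preimage tree and sections}
Let $K=\C(X)$ and let $v_0\in X(\overline K)$ be the generic point. The vertices of level $n$ of the preimage tree $T$ are the points $v\in X(\overline K)$ with $f^n(v)=v_0$, and the parent of $v$ is $f(v)$. Then $G=\Gal(\Omega/K)$, where $\Omega$ is generated by all vertices. For $J\leq G$, write $J_n$ for the permutation group induced by $J$ on level $n$. The group $G_n=\Mon(f^n)$ is transitive.

Each vertex $v$ is again a generic point, and defines an isomorphism $v^*:K\to\C(v)$. An extension of $v^*$ to $\overline K$ identifies $T$ with the subtree $T_v$ of descendants of $v$. Restricting to $T_v$, we obtain a \emph{surjective} homomorphism
$$\Stab_G(v)=\Gal(\Omega/\C(v))\to G,\qquad g\mapsto g|_v,$$
which is canonical up to an inner automorphism. We call $g|_v$ the \emph{section} of $g$ at $v$. For a closed normal subgroup $J\lhd G$, let $J^{[n]}$ be the image of $\Stab_J(v)$ under this map, where $v$ has level $n$. It is a closed normal subgroup of $G$ which does not depend on $v$, and $(J^{[n]})^{[m]}=J^{[n+m]}$.

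\begin{lemma}\label{lem:orbits}
Let $J\leq H\leq G$ be closed subgroups with $[H:J]<\infty$. Assume that $H=G$, or that $J$ and $H$ are normal in $G$. Then for all large $n_0$, any two vertices in one $H$-orbit which have a common ancestor of level $n_0$ lie in one $J$-orbit.
\end{lemma}
\begin{proof}
The number of $J$-orbits in an $H$-orbit of level $n$ depends only on $n$. It is nondecreasing and at most $[H:J]$, and hence constant for $n\geq n_0$. Passing to ancestors of level $n_0$ is then injective on the $J$-orbits within an $H$-orbit.
\end{proof}

\subsection{Inertia groups}\label{sec:inertia}
Let $\fP$ be a valuation of $\Omega$ extending $\ord_P$. For a vertex $v$ of level $n$, the valuation $\fP\circ v^*$ is equivalent to $\ord_E$ for a divisor $E$ with $f^n(E)=P$. We then say that $v$ \emph{lies on} $E$. Every such $E$ occurs, and the vertices of level $n$ lying on $E$ form one orbit, of size $e_n(E)r_n(E)$, of the decomposition group of $\fP$.

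The inertia group of $\fP$ is procyclic. Let $\tau_P$ denote a topological generator. Up to conjugacy, the closed subgroup generated by $\tau_P^m$ depends only on $P$ and $m$. We use the following standard fact repeatedly:
\begin{quote}
If $v$ has level $n$ and lies on $E$, then its $\tau_P$-orbit has length $e_n(E)$, and the section of $\tau_P^{e_n(E)}$ at $v$ generates an inertia group over $E$.
\end{quote}
In particular, $\tau_P\neq1$ if and only if $P$ is post-critical. If $P$ is noncuspidal, each orbit length divides a member of $\Lambda(P)$ by \eqref{eq:Lambda}. Hence
\begin{equation}\label{eq:order}
\tau_P^m=1\iff\text{every member of $\Lambda(P)$ divides }m.
\end{equation}

\section{A criterion for largeness}\label{sec:criterion}

\begin{defn}
A closed normal subgroup $M\lhd G$ \emph{isolates} $s\in G$ if there are vertices $v,w$ in one $M$-orbit, and $g\in M$ fixing both, such that $g|_v$ is conjugate to $s$ and $g|_w=1$. We call $(v,w,g)$ a \emph{witness} for $s$.
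\end{defn}

\begin{remark}\label{rem:isolate}
If $M$ isolates $s$, it isolates every element of the closed subgroup generated by $s$. It also isolates the section of $s$ at any vertex fixed by $s$. Indeed, if $w=tv$ with $t\in M$, replace $v$ by the corresponding descendant $v'$, and $w$ by $tv'$.
\end{remark}

The commutator in the following proof is familiar from the theory of branch groups, cf.\ \cite{Gri}.

\begin{prop}\label{prop:criterion}
Let $M\neq 1$ be the closed normal subgroup of $G$ generated by a set $S$. Suppose that $M\subseteq M^{[1]}$, and that $M$ isolates every $s\in S$. Then:\\
(1) $G$ is not virtually solvable.\\
(2) If $S$ is finite, there is $\lambda>1$ with $\log\#G_n\geq\lambda^n$ for all large $n$.
\end{prop}
\begin{proof}
We first note that witnesses can be pushed down the tree. Let $(v,w,g)$ be a witness for $s$ of level $m$, with $w=tv$ and $t\in M$, and let $u$ be any vertex of level $n$. Since $M\subseteq M^{[n]}$, there are elements of $\Stab_M(u)$ with sections $g$ and $t$. They give a witness for $s$ of level $n+m$ whose two vertices descend from $u$.

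(1) Let $J\lhd G$ be a closed normal subgroup which has finite index in $M$. By the above and Lemma \ref{lem:orbits}, each $s\in S$ has, for all large $n$, a witness $(v,w,g)$ of level $n$ with $w=tv$ and $t\in J$. The element $t^{-1}g^{-1}t$ acts trivially on $T_v$. Hence $gt^{-1}g^{-1}t$ fixes $v$ and has section $g|_v$. Writing $[M,J]$ for the closed commutator subgroup, we get $s\in[M,J]^{[n]}$ for all large $n$. Thus any finitely many conjugates of elements of $S$ lie in a quotient of a subgroup of $[M,J]$. It follows that $M$ satisfies every group law satisfied by $[M,J]$.

If $G$ were virtually solvable, we could choose $J$ solvable. As $[M,J]\subseteq J$, the group $M$ would then be solvable. Taking $J=M$ would next show that the derived length of $M$ is at most that of $[M,M]$, contradicting $M\neq1$.

(2) Let $s_1,\ldots,s_k$ be the nontrivial elements of $S$, and choose witnesses $(v_i,w_i,g_i)$ for them of a common level $m$. Put
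$$A_i:=\{g|_{v_i}\,:\,g\in \Stab_M(v_i)\cap\Stab_M(w_i),\ g|_{w_i}=1\}.$$
This is a closed subgroup of $G$ containing a conjugate of $s_i$. Let $a(n):=\max_i\log\#(A_i)_n$ and $b(n):=\log\#M_n$. Taking sections at $w_i$ maps $\Stab_M(w_i)_{n+m}$ onto a group containing $M_n$, and a subgroup of the kernel maps onto $(A_i)_n$. Hence
\begin{equation}\label{eq:recursion}
b(n+m)\geq b(n)+a(n).
\end{equation}
Since $a(n)\geq\log 2$ for large $n$, this gives $b(n)\to\infty$.

We next bound $b(n)$ in terms of $a(n)$. The group $A_i$ is normalized by the sections at $v_i$ of the elements of $\Stab_G(v_i)\cap\Stab_G(w_i)$, and these form an open subgroup of $G$. Choose an open normal subgroup $H\lhd G$ which normalizes every $A_i$. The groups $A_i\cap H$ have in total at most $c:=k[G:H]$ conjugates in $G$, all normal in $H$. Their product $B$ is a closed normal subgroup of $G$ with $\log\#B_n\leq c\,a(n)$.

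The images in $G/B$ of the conjugates of the $A_i$ are finitely many finite subgroups. A finite conjugation-invariant set of torsion elements generates a finite group, by Dietzmann's lemma \cite[14.5.7]{Rob}. Hence $M$ has finite image in $G/B$, and $b(n)\leq c\,a(n)+c'$ for a constant $c'$. Now \eqref{eq:recursion} gives $b(n+m)\geq(1+\frac1{2c})b(n)$ for all large $n$, and the assertion follows.
\end{proof}

For maps which are not PCF, the growth comes instead from a classical bound.

\begin{lemma}\label{lem:support}
A transitive group of degree $m$ which contains a nontrivial element moving at most $k$ points has order at least $2^{m/k}$.
\end{lemma}
\begin{proof}
Choose conjugates of this element successively, each moving a point fixed by the previous ones. At least $m/k$ can be chosen, and each at least doubles the order of the group generated.
\end{proof}

\section{Orbifold fundamental groups of PCF maps}\label{sec:pi1}
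In this section $f$ is PCF. Let $U$ be the complement, in the smooth locus of $X$, of the finitely many divisors with $\nu>1$. Denote a small loop around a divisor $P$ by $\gamma_P$, and put
$$\Gamma:=\pi_1(U)/\langle\!\langle\gamma_P^{\nu(P)}:1<\nu(P)<\infty\rangle\!\rangle.$$
This group is finitely generated. Let $p:\widetilde U\to U$ be the corresponding Galois covering.

For dense Zariski open $V\subseteq U$, the map $\pi_1(V)\to\Gamma$ is onto. Its kernel is normally generated by the $\gamma_E^{\nu(E)}$, where $E$ runs over the noncuspidal divisors disjoint from $V$. By \eqref{eq:Lambda}, the map $f$ therefore induces an endomorphism $\varphi$ of $\Gamma$, defined up to an inner automorphism, and $f^n$ lifts to a holomorphic map
$$\tilde f_n:p^{-1}(U\cap f^{-n}(U))\to\widetilde U.$$

Let $M_f\lhd G$ be the closed normal subgroup generated by the $\tau_P^{\nu(P)}$ with $P$ noncuspidal. By purity of the branch locus, monodromy gives a homomorphism $\Gamma\to G/M_f$ with dense image. By Lemma \ref{lem:parabolic} and \eqref{eq:order}, we have $M_f=1$ if and only if $f$ is parabolic.

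\subsection{Polynomial growth}
The following is an analogue of the theorem of Franks, Shub and Gromov on expanding maps, see \cite{Gro}. Since $f$ need not be expanding, we use contraction of inverse branches on average, as in \cite{BD}, and conclude with the averaging argument of \cite{CS}.

\begin{prop}\label{prop:nilpotent}
The group $\Gamma$ is virtually nilpotent.
\end{prop}
\begin{proof}
By Gromov's theorem \cite{Gro}, it suffices to show that $\Gamma$ has polynomial growth. We do so by constructing almost invariant functions on $\Gamma$ with small support. Below, $c_1,c_2,\ldots$ are positive constants independent of $n$.

We may assume $\cL$ is very ample. Equip it with a Fubini--Study metric, with curvature form $\omega$. Then $q^{-1}f^*\omega=\omega+dd^c\psi$ for a continuous function $\psi$ on $X$. Hence $\omega_n:=q^{-n}(f^n)^*\omega$ equals $\omega+dd^c\psi_n$, where the functions $\psi_n=\sum_{j<n}q^{-j}\psi\circ f^j$ are uniformly bounded. Let $\sigma\neq0$ be a section of some $\cL^{\otimes k}$ which vanishes on $X\setminus U$ and has $\|\sigma\|\leq1$. Integrating by parts on a resolution of $X$ gives
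$$\int\log\|\sigma\|\,(\omega_n^N-\omega^N)=\sum_{j=0}^{N-1}\int\psi_n\,([\sigma=0]-k\omega)\wedge\omega_n^j\wedge\omega^{N-1-j}.$$
Each integral on the right is taken against a difference of two positive measures of mass $k\cL^N$. So $\int|\log\|\sigma\||\,\omega_n^N$ is bounded. Fix a small ball $V\Subset U$ and a lift $\widetilde V\subset \widetilde U$, and put $\varepsilon:=\frac12\int_V\omega^N$. By the bound just obtained, there is a compact $Y\subset U$ with
\begin{equation}\label{eq:tight}
\int_{X\setminus Y}((f^n)^*\omega)^N\leq\varepsilon d^n\quad\text{for all }n.
\end{equation}

Choose a smooth function $\chi\geq0$ with compact support on $\widetilde U$ whose sum over $p^{-1}(x)$ is at least $1$ for each $x\in Y$. Each fiber of $p$ meets $\supp\chi$ in at most $c_1$ points. Define
$$F_n(y):=\sum_{\tilde f_n(x)=y}\chi(x),\qquad h_y(\gamma):=F_n(\gamma y)\quad(y\in\widetilde U,\ \gamma\in\Gamma).$$
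The function $F_n$ is bounded, and is smooth outside a proper analytic subset. For almost all $y$, the function $h_y$ is supported on at most $c_1d^n$ elements, and its $\ell^1$-norm $\|h_y\|$ is at least the number of points of $f^{-n}(p(y))$ in $Y$. By \eqref{eq:tight},
\begin{equation}\label{eq:mass}
\int_{\widetilde V}\|h_y\|\,\omega^N\geq 2\varepsilon d^n-\varepsilon d^n=\varepsilon d^n.
\end{equation}

We next bound the gradient of $F_n$. Let $\kappa(x)$ be the norm of the inverse of the differential of $f^n$ at $x$. Diagonalizing $(f^n)^*\omega$ with respect to $\omega$ shows that $\kappa^2((f^n)^*\omega)^N\leq N((f^n)^*\omega)^{N-1}\wedge\omega$. The right side has mass $Nq^{n(N-1)}\cL^N$. The Cauchy--Schwarz inequality therefore gives
\begin{equation}\label{eq:gradient}
\int_{\widetilde U}|dF_n|\,\omega^N\leq c_2\int_X\kappa\,((f^n)^*\omega)^N\leq c_3d^nq^{-n/2}.
\end{equation}
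As a proper analytic subset has real codimension at least two, $F_n$ lies in $W^{1,1}_{\rm loc}$.

Let $A$ be a finite symmetric generating set of $\Gamma$. Let $O\Subset\widetilde U$ be a connected open set with smooth boundary containing $\widetilde V$ and all $a\widetilde V$, $a\in A$. The Poincar\'e inequality on $O$, applied to $F_n\circ\gamma$, gives
$$\sum_{a\in A}\int_{\widetilde V}|F_n(\gamma ay)-F_n(\gamma y)|\,\omega^N\leq c_4\int_{\gamma O}|dF_n|\,\omega^N.$$
The sets $\gamma O$ have bounded overlap. Summing over $\gamma$ and comparing \eqref{eq:gradient} with \eqref{eq:mass}, we find $y$ for which $h:=h_y$ is nonzero and satisfies
$$\#\supp h\leq c_1d^n,\qquad \|h(\cdot\, a)-h\|\leq c_5q^{-n/2}\|h\|\quad(a\in A).$$
For $b\in\Gamma$ of word length at most $R_n:=q^{n/2}/(2c_5)$, it follows that $\|h(\cdot\,b)-h\|\leq\|h\|/2$, and hence that $\sum_{\gamma\in\supp h}h(\gamma b)\geq\|h\|/2$. On the other hand, the sum of the left side over all $b\in\Gamma$ is $\|h\|\cdot\#\supp h$. Thus the ball of radius $R_n$ has at most $2c_1d^n=O(R_n^{2N})$ elements, as required.
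\end{proof}

\subsection{A finite cover and its Albanese map}\label{sec:cover}
By Proposition \ref{prop:nilpotent}, some homomorphism from $\Gamma$ to a finite group has a torsion-free nilpotent kernel. Let $\Gamma'$ be the intersection of the kernels of all homomorphisms to this finite group. It is a torsion-free nilpotent normal subgroup of finite index, and $\varphi(\Gamma')\subseteq\Gamma'$.

Let $\pi:X'\to X$ be the corresponding finite normal Galois cover. Then $f$ lifts to an endomorphism $f'$ of $X'$, polarized by $\pi^*\cL$. By Lemma \ref{lem:cusp}(1), the cuspidal divisors of $f'$ are exactly those lying over cuspidal divisors of $f$. Let $U'$ be their complement in the smooth locus of $X'$.

Since $\Gamma'$ is torsion-free, the ramification index $a(P)$ of $\pi$ over a noncuspidal divisor $P$ is the order of $\gamma_P$ in $\Gamma$, and it divides $\nu(P)$. Hence the loops $\gamma_P^{a(P)}$ normally generate the kernel of $\pi_1(U)\to\Gamma$, and so $\pi_1(U')=\Gamma'$.

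Let $\alpha:U'\to B$ be the universal morphism to a semiabelian variety \cite{Iit,Ser}. It identifies $\pi_1(B)$ with $H_1(U',\Z)$ modulo torsion, and its image lies in no translate of a proper algebraic subgroup. The map $\alpha\circ f'$ is defined outside a subset of codimension at least two in $U'$, so it extends to $U'$. Hence
$$\alpha\circ f'=f_B\circ\alpha,$$
where $f_B$ is a group endomorphism of $B$ followed by a translation. Since $f'$ is dominant, $f_B$ is onto, and thus finite and \'etale.

\begin{lemma}\label{lem:open}
Let $P$ be a periodic noncuspidal divisor with $\#\Lambda(P)>1$, and let $Z\leq G$ be a decomposition group over $P$. Then $ZM_f$ has finite index in $G$.
\end{lemma}
\begin{proof}
Suppose on the contrary that the index is infinite. Let $P'$ be a component of $\pi^{-1}(P)$ which is fixed by an iterate $f'^k$, and let $P^\circ$ be the smooth locus of $P'\cap U'$. The image of $\pi_1(P^\circ)\to\Gamma'\to G/M_f$ lies in a conjugate of $ZM_f/M_f$. Hence the image of $\pi_1(P^\circ)$ in $\Gamma'$ has infinite index. As $\Gamma'$ is finitely generated and nilpotent, the same holds in its abelianization. That is, $H_1(P^\circ,\Q)\to H_1(B,\Q)$ is not onto.

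It follows that the smallest semiabelian subvariety $B_0$ which has a translate containing $\alpha(P^\circ)$ is proper. This translate is preserved by $f_B^k$, so $f_B^k$ descends to an \'etale self-map $\bar f$ of $B/B_0$. The induced map $\beta:U'\to B/B_0$ is nonconstant, is constant on $P^\circ$, and satisfies $\beta\circ f'^{kn}=\bar f^n\circ\beta$.

We claim that no iterate of $f'$ ramifies over $P'$. Otherwise some $f'^{kn}$ ramifies along a divisor $E'$ which it maps to $P'$. The differential of $\beta\circ f'^{kn}$ then vanishes along $E'$, and since $\bar f$ is \'etale, so does the differential of $\beta$. The same applies to every divisor in the backward orbit of $E'$ under $f'^k$. There are infinitely many of these, as $E'$ is noncuspidal. Hence $\beta$ is constant, a contradiction which proves the claim.

Every component of $\pi^{-1}(P)$ is mapped to a periodic one by an iterate of $f'$, so the claim holds for all components. Now let $f^n(E)=P$, where $E$ is not post-critical, so that $a(E)=1$. Computing the ramification index of $f^n\circ\pi=\pi\circ f'^n$ along a divisor over $E$ gives $e_n(E)=a(P)$. Thus $\Lambda(P)=\{a(P)\}$, contrary to our assumption.
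\end{proof}

\section{The main theorem and its consequences}\label{sec:main}

\begin{theorem}\label{thm:main}
Suppose $f$ is not parabolic. Then there is a set $S\subseteq G$ generating a closed normal subgroup $M\neq1$ such that $M\subseteq M^{[1]}$ and $M$ isolates every element of $S$. If $f$ is PCF, then $S$ may be chosen finite.
\end{theorem}

We treat the two cases separately.

\begin{proof}[Proof of Theorem \ref{thm:main} for PCF maps]
Take $M=M_f$, which is nontrivial as $f$ is not parabolic. It is generated as a closed normal subgroup by the elements $\tau_P^\ell$ with $P$ noncuspidal and $\ell\in\Lambda(P)$. Since $f$ is PCF, finitely many of them suffice. By \S\ref{sec:inertia} and \eqref{eq:Lambda}, up to conjugacy and the choice of generator, $\tau_P^\ell$ is a section at level $n$ of $\tau_{f^n(P)}^{e_n(P)\ell}$, which is an element of the same kind. Taking $n=1$ gives $M\subseteq M^{[1]}$. Taking $n$ large and using Remark \ref{rem:isolate}, it remains to show that $M$ isolates $\tau_P^\ell$ when $P$ is periodic and $\tau_P^\ell\neq 1$.

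Fix a valuation over such a $P$, with decomposition group $Z$ and inertia generator $\tau_P$. By \eqref{eq:order} we have $\#\Lambda(P)>1$, so $ZM$ has finite index in $G$ by Lemma \ref{lem:open}. Let $n_0$ be a multiple of the period of $P$ for which Lemma \ref{lem:orbits} applies to $ZM\leq G$. Choose a divisor $E$, not post-critical, with $f^k(E)=P$ and $e_k(E)=\ell$. Replacing $E$ by an iterated preimage, we may assume $k$ is also a multiple of the period. Put $n:=n_0+k$.

Let $w$ be a vertex of level $n$ lying on $E$. Its ancestor of level $n_0$ lies on $P$. Since $f^k(P)=P$, this ancestor also has a descendant $v'$ of level $n$ lying on $P$. By the choice of $n_0$ we have $w\in MZv'$. Thus the $M$-orbit of $w$ contains a vertex $v\in Zv'$, and $v$ again lies on $P$.

Consider $g:=\tau_P^{e_n(P)\ell}\in M$. It fixes $v$, and $g|_v$ generates a conjugate of the closed subgroup generated by $\tau_P^\ell$. Since $e_n(E)=e_{n_0}(P)\ell$ divides $e_n(P)\ell$, it also fixes $w$. Finally $g|_w$ lies in an inertia group over $E$, which is trivial. Hence $M$ isolates $\tau_P^\ell$.
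\end{proof}

In the remaining case we use logarithmic forms in the manner of Darboux and Jouanolou, cf.\ \cite{Can}.

\begin{proof}[Proof of Theorem \ref{thm:main} for maps that are not PCF]
Let $C$ be a critical divisor with infinite forward orbit. Choose $P_0$ so far along this orbit that every critical divisor whose forward orbit meets that of $C$ is mapped to $P_0$ by a positive iterate of $f$. Put $P_i:=f^i(P_0)$ and $\tau_i:=\tau_{P_i}$. Such a critical divisor reaches $P_{i+n}$ exactly once, after more than $n$ steps, and it is at $P_i$ exactly $n$ steps earlier. Therefore:
\begin{equation}\label{eq:wandering}
\begin{gathered}
\text{if $f^n(E)=P_{i+n}$, then $e_n(E)=1$,}\\
\text{and either $E=P_i$ or $E$ is not post-critical.}
\end{gathered}
\end{equation}
Thus $\tau_{i+n}$ fixes level $n$ pointwise. Its section at a vertex of level $n$ generates an inertia group over $P_i$ if the vertex lies on $P_i$, and is trivial otherwise. Let $M$ be the closed normal subgroup generated by $S:=\{\tau_0,\tau_1,\ldots\}$. Then $M\neq1$ and $M\subseteq M^{[1]}$. Assume on the contrary that $M$ does not isolate some $\tau_i$.

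Let $X_n$ be the normalization of $X$ in the field generated by level $n$. Each vertex $v$ of level $m\leq n$ may be viewed as a finite morphism $v:X_n\to X$. We claim that $v^*P_i=w^*P_i$ for every $w\in Mv$. Indeed, let $Q$ be a component of $v^*P_i$, and extend $\ord_Q$ to $\Omega$. The resulting valuation lies over $P_{i+m}$, and $v$ lies on $P_i$. If $w$ did not lie on $P_i$, an inertia element of this valuation would give a witness for $\tau_i$. So $Q$ is a component of $w^*P_i$. By \eqref{eq:wandering}, its multiplicity in either pullback is the ramification index of $v_0:X_n\to X$ along $Q$. The claim follows by symmetry. Applying it to the ancestors of $v$ and $w$, and noting that $f^k\circ v=f^k\circ w$ for $k\geq m$, we get
\begin{equation}\label{eq:saturated}
v^*(f^k)^*P_i=w^*(f^k)^*P_i\quad\text{for all }k\geq0\text{ and }w\in Mv.
\end{equation}

The Weil class group of $X$ is an extension of a finitely generated group by the Picard variety of a resolution of $X$, and $f^*$ acts on the latter as an algebraic endomorphism. Hence $f^*$ is annihilated on the class group by a monic polynomial $\sum_{k=0}^{k_0}a_kt^k\in\Z[t]$. Choose $u\in K^*$ with divisor $\sum_k a_k(f^k)^*P_i$, and put $u_j:=u\circ f^j$. Since $P_i$ is not periodic, the divisors $(f^k)^*P_i$ have no common components. Consequently
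\begin{equation}\label{eq:ord}
\ord_E(u_{n-k_0})\neq 0\quad\text{whenever }f^n(E)=P_i\text{ and }n\geq k_0.
\end{equation}
By \eqref{eq:saturated}, the functions $v^*u_j/w^*u_j$ have neither zeros nor poles, and so are constant. Let $\eta$ be a nonzero wedge product of forms $du_j/u_j$, with as many factors as possible. Then
\begin{equation}\label{eq:eta}
v^*\eta=w^*\eta\ \text{ for }w\in Mv,\qquad \frac{du_j}{u_j}\wedge\eta=0\ \text{ for all }j.
\end{equation}

The backward orbit of $C$ contains infinitely many divisors $E$ with $f^n(E)=P_i$ for some $n\geq k_0$, and each has $e:=e_n(E)>1$. Choose one along which $\eta$ is regular and does not vanish. Fix a valuation over $P_i$ with inertia generator $\tau_i$, and let $Q$ be its center on $X_n$. Let $v$ be a vertex of level $n$ lying on $E$.

Near a general point of $Q$, the element $\tau_i$ acts as a complex reflection, and $v$ is the quotient map by $\langle\tau_i^e\rangle$. There are therefore analytic coordinates $(x,y_1,\ldots,y_{N-1})$ on $X$, with $E=\{x=0\}$, in which $\tau_i$ induces $(x,y)\mapsto(\zeta x,y)$ for a root of unity $\zeta$ of order $e$. Write $\eta=\eta_0+dx\wedge\eta_1$, where $\eta_0$ and $\eta_1$ do not involve $dx$. By the first part of \eqref{eq:eta}, with $w=\tau_iv$, the form $\eta$ is invariant under this map. As $\zeta\neq1$, this forces $\eta_1$ to vanish on $x=0$. Taking the residue along $E$ in the second part of \eqref{eq:eta}, and using \eqref{eq:ord}, shows that $\eta_0$ vanishes on $x=0$ as well. Thus $\eta$ vanishes along $E$, contradicting the choice of $E$.
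\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro}]
(1) Here $f$ is PCF and $M_f=1$, so $\Gamma$ has dense image in $G$. By Proposition \ref{prop:nilpotent}, $G$ is virtually nilpotent. The group $\Gamma'$ has a subnormal series with finitely many cyclic quotients, say $h$. As $G_n$ is a quotient of $\Gamma$ of exponent dividing $(d!)^n$, we get $\#G_n\leq[\Gamma:\Gamma'](d!)^{hn}$.

(2) Theorem \ref{thm:main} and Proposition \ref{prop:criterion} give all assertions except the growth for maps that are not PCF. For these, keep the notation of the last proof, and choose $k$ such that $\tau_0$ acts nontrivially on level $k$. By \eqref{eq:wandering}, the element $\tau_n$ acts nontrivially on level $n+k$, and moves only descendants of the $r_n(P_0)$ vertices of level $n$ lying on $P_0$. By \eqref{eq:degree}, we have $r_n(P_0)\leq q^{n(N-1)}\deg P_0$. Lemma \ref{lem:support} now gives $\log_2\#G_{n+k}\geq q^n/\deg P_0$.
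\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:spec}]
Let $A_n\leq\Sym(d^n)$ be the monodromy group of $f^n$ over $k$. It contains $G_n$ as a normal subgroup. For every $a\in\mP^N(k)$, the Galois group of $k(f^{-n}(a))/k$ is a subquotient of $A_n$, and by Hilbert's irreducibility theorem it is $A_n$ outside a thin set. This gives (2). If $f$ is parabolic, then $G_n$ is generated by a bounded number $h$ of elements. Its centralizer in $\Sym(d^n)$ has order at most $d^n$, so $\#A_n\leq d^n(\#G_n)^h$, which gives (1).
\end{proof}

\begin{example}\label{exam:sharp}
(1) Let $g$ be a rational function of degree $q$ which is not PCF, and let $f$ be the induced endomorphism of $\mP^N=\Sym^N\mP^1$. Then $f$ is not PCF, and $\Mon(f^n)$ is a quotient of $\Mon(g^n)\wr S_N$. Hence $\log\#\Mon(f^n)=O(q^n)$, whereas the full automorphism group of the first $n$ levels of $T$ has logarithmic order about $q^{nN}$. So Theorem \ref{thm:intro}(2) fails in general for $\lambda>q$.\\
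(2) The polarization is needed. For the polynomial map $(x,y)\mapsto(x^2,(x-1)y^2)$, the field generated by level $n$ is a Kummer extension of $\C(x^{1/2^n},y)$. The iterated monodromy group is therefore metabelian. On the other hand, this field contains a square root of $(\xi+1)/(\xi-1)$ for every $2^n$-th root $\xi$ of $x$, so its degree is at least $2^{2^{n-1}}$. Thus solvability and doubly exponential growth occur together.
\end{example}

\section{Affine Weyl groups}\label{sec:weyl}
We deduce Theorem \ref{thm:bowman} from Theorem \ref{thm:intro} and the following description of the virtually abelian case. Recall that for a PCF map, $\IMG(f)$ is the image in $G$ of the fundamental group of the complement of the post-critical divisors in the smooth locus. It is dense in $G$. If $f$ is parabolic, it is the image of $\Gamma$, and the stabilizers in $\Gamma$ of the vertices of level $n$ are the conjugates of $\varphi^n(\Gamma)$. We use the notation of \S\ref{sec:cover}, with $\varphi$ normalized so that it restricts to $f'_*$ on $\Gamma'$.

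\begin{prop}\label{prop:abelian}
Suppose $f$ is parabolic and $\IMG(f)$ is virtually abelian. Then $\alpha:U'\to B$ is an open immersion, and the complement of its image has codimension at least two.
\end{prop}
\begin{proof}
We shall use the following observation. If a dominant rational map $X'\dashrightarrow Z$ semiconjugates $f'$ to a self-map $h$ of $Z$, then
\begin{equation}\label{eq:factor}
\deg h=q^{\dim Z}.
\end{equation}
Indeed, after a Stein factorization we may assume that the general fibers are irreducible, say of dimension $k$. They have equal degrees with respect to $\pi^*\cL$, so by the projection formula $f'$ maps a general fiber onto another with degree $q^k$.

We first show that $\deg f_B=d$. By assumption, $\Gamma'$ has a subgroup $\Gamma''$ of finite index such that $[\Gamma'',\Gamma'']\subseteq\varphi^n(\Gamma)$ for all $n$. Since $\Gamma'$ is finitely generated and nilpotent, $[\Gamma'',\Gamma'']$ has finite index in the kernel of $\Gamma'\to\pi_1(B)$. Hence $\varphi^n(\Gamma')$ meets this kernel in a subgroup of bounded index. So $d^n=[\Gamma:\varphi^n(\Gamma)]$ and $(\deg f_B)^n$ agree up to bounded factors, which gives $\deg f_B=d$.

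Since $\Gamma'\to\pi_1(B)$ is onto, the pullback $\widehat U\to U'$ of $f_B$ along $\alpha$ is an irreducible cover of degree $d$. The map $f'$ factors through it, so
\begin{equation}\label{eq:cartesian}
(f',\alpha):U'\dashrightarrow\widehat U\quad\text{is birational.}
\end{equation}
In particular, the closure $Z$ of $\alpha(U')$ satisfies $f_B^{-1}(Z)=Z$, and \eqref{eq:factor} gives $\dim Z=N$.

Let $\Sigma\subseteq B$ be the union of the kernels of the linear parts of the maps $f_B^n$, and let $B_1$ be the identity component of its Zariski closure. A proportion of each kernel which is bounded below lies in $B_1$. Hence the linear part of $f_B$ has degree $d$ on $B_1$, and $f_B$ induces an automorphism of $B/B_1$. By \eqref{eq:factor}, the image of $Z$ in $B/B_1$ is a point, so $B_1=B$. Thus $\Sigma$ is dense, and since $Z$ is $\Sigma$-invariant, $Z=B$. We also conclude:
\begin{quote}
$(*)$ A finite set of divisors of $B$ which is closed under taking preimages by $f_B$ is empty.
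\end{quote}
Indeed, as in Lemma \ref{lem:cusp}, the union of such a set equals its own preimage, and so is $\Sigma$-invariant.

By \eqref{eq:cartesian}, assertion $(*)$ applies to the set of divisors of $B$ which ramify in the finite extension $\C(X')/\C(B)$. By purity, this extension comes from a finite \'etale cover of $B$. As $\alpha$ factors through this cover and is onto on fundamental groups, $\alpha$ is birational.

By the chain rule, the finitely many divisors of $U'$ along which the Jacobian of $\alpha$ vanishes form a set closed under taking preimages by $f'$. They are noncuspidal, so there are none. Hence $\alpha$ is \'etale, and thus an open immersion. Finally, $f'$ maps noncuspidal divisors to noncuspidal divisors, so $(*)$ applies to the set of divisors of $B$ disjoint from $\alpha(U')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bowman}]
Let $X$ be the compactification. The set $X\setminus\C^N$ is a union of divisors which contains its own preimage, so these divisors are cuspidal. As $\IMG(f)$ is virtually abelian, so is $G$, and $f$ is parabolic by Theorem \ref{thm:intro}.

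The complement $Y$ of all cuspidal divisors in $X$ is $\C^N$ with a possibly empty hypersurface removed. Hence $Y':=\pi^{-1}(Y)$ is a normal affine variety with smooth locus $U'$. By Proposition \ref{prop:abelian}, the varieties $Y'$, $U'$ and $B$ have the same regular functions. These generate the function field of $B$, so $B$ is a torus and $Y'=B$.

Write $B=\C^N/\Z^N$, so that $\Gamma'=\Z^N$. The group $\Gamma$ is then the group of all lifts to $\C^N$ of the elements of $\Gal(X'/X)$, and $Y=\C^N/\Gamma$. Its elements are affine maps with integral linear part. The finite group $\Gamma/\Gamma'$ has a fixed point on $\C^N/\R^N$, so after a translation $\Gamma$ is a crystallographic group on $\R^N$. Moreover, $f'$ lifts to an affine map $F$ with $F\gamma F^{-1}=\varphi(\gamma)$ for $\gamma\in\Gamma$.

By Lemma \ref{lem:cusp}, there is $k\geq 1$ such that $(f'^k)^*P'=q^kP'$ for every component $P'$ of $X'\setminus B$. Hence $f'^k$ pulls back each character of $B$ to a constant multiple of its $q^k$-th power. That is, $F^k(z)=mz+b$ with $m=q^k$ and $b\in\C^N$. Let $o$ be the fixed point of $F^k$. An element $\gamma$ of the kernel of $\Gamma\to\IMG(f)$ lies in $F^{kn}\Gamma F^{-kn}$ for all $n$, so $\gamma o-o\in m^n(\Gamma o-o)$ for all $n$. Since $\Gamma o$ is discrete, $\gamma o=o$. Being normal, the kernel fixes $\Gamma o$ pointwise, and is therefore trivial.

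Thus $\Gamma\cong\IMG(f)\cong\widetilde W$. By Bieberbach's theorem, isomorphic crystallographic groups are affinely conjugate. So $\Phi$ has rank $N$, and after an affine change of coordinates $\Gamma=\widetilde W$. Then $Y=\C^N/\widetilde W$ is isomorphic to affine space. It has no nonconstant units, so $Y$ is all of the original $\C^N$.

It remains to remove the translation $b$, which we now write in the new coordinates. Let $L$ be the group of $c\in\C^N$ with $c-wc\in Q^\vee$ for all $w\in W$. Translations by $L$ normalize $\widetilde W$, and summing over $W$ shows that $L/Q^\vee$ is finite. Since $F^kWF^{-k}\subseteq\widetilde W$, we have $b\in L$. Hence $F^k$ maps the finite set $L/Q^\vee$ to itself, and has a periodic point $c$ there, say of period $j$. After conjugating by the translation by $c$, the map $F^{kj}$ agrees with $z\mapsto m^jz$ modulo $Q^\vee$. Therefore $f^{kj}$ is conjugate to $T_{\Phi,m^j}$.
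\end{proof}

\begin{remark}\label{rem:bowman}
The assumption on the compactification cannot be dropped. The map $f(x,y)=(T_2(x),T_3(y))$ is PCF, and $\IMG(f)$ is a product of two infinite dihedral groups, that is, the affine Weyl group of type $A_1\times A_1$. However, $f^k$ has dynamical degrees $3^k$ and $6^k$, while a map $T_{\Phi,m}$ of $\C^2$ has dynamical degrees $m$ and $m^2$. So no iterate of $f$ is conjugate to a Chebyshev-like map.
\end{remark}

\end{document}
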